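\documentclass[11pt]{article}

\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\Dir}{\mathcal E}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\Inf}{\mathrm I}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}

\title{Dense traces and the optimal size of influential coalitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

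\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a Boolean function of $n$ independent random variables. We prove that for every $\eps>0$ there are a value $b$ and a set $S$ of variables with
$$
|S|\leq \frac{C}{\eps^3}\cdot\frac{n}{\log^2n}
$$
such that, with probability at least $1-\eps$ over the variables outside $S$, those in $S$ can be chosen so that $f=b$. This improves the bound $O(n/\log n)$ of Kahn, Kalai and Linial and matches the construction of Ajtai and Linial. It therefore determines the order of the largest coalition that a one-round coin-flipping protocol can withstand. The theorem holds on arbitrary product spaces and for functions with any fixed number of values.

The main tool is an isoperimetric estimate for traces: a subset of the cube with Dirichlet eigenvalue $\Lambda\leq n^{1/20}$ has a trace of density at least $\exp(-2-C\Lambda/\log n)$ on all but $n^{4/5}$ coordinates. As an application, among $r$-cross-intersecting families at the critical sum of biases, one family becomes negligible after $O(n/\log^2n)$ points are deleted.

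\medskip
\noindent\textbf{2020 Mathematics Subject Classification.}
Primary 05D05; Secondary 06E30, 60E15, 68Q87.

\medskip
\noindent\textbf{Keywords.}
Influence of coalitions; collective coin flipping; traces; isoperimetry; cross-intersecting families.
\end{abstract}

\section{Introduction}

Suppose that $n$ players announce independent random values, and that a fixed function of the announcements determines an outcome. A \emph{coalition} is a set of players who may wait for the others and then announce whatever they wish. Ben-Or and Linial~\cite{BL} asked how large a coalition such a procedure can withstand.

Let $\Omega=\Omega_1\times\cdots\times\Omega_n$ be a product of finite or standard Borel probability spaces, with product measure $\mu$. All functions are Borel, $[n]=\{1,\ldots,n\}$, and logarithms are natural. For $S\subseteq[n]$, write $x\sim_Sy$ if $x_j=y_j$ for all $j\notin S$, and put
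$$
\A^S=\{x\in\Omega: x\sim_Sy\text{ for some }y\in\A\}.
$$
Thus $\mu(\A^S)$ is the probability that the coalition $S$ can steer the input into $\A$. For a family $\A\subseteq2^{[n]}$ and the uniform measure, it is the density of the \emph{trace} of $\A$ on $[n]\setminus S$. When $\Omega$ is finite, the \emph{influence} of $S$ on $\phi:\Omega\to\mathbb R$ is
$$
\Inf_S(\phi)=\E_\mu\osc_S\phi,
\qquad\text{where}\qquad
\osc_S\phi(x)=\max_{y\sim_Sx}\phi(y)-\min_{y\sim_Sx}\phi(y).
$$
On the uniform cube there are two classical bounds.

\begin{theorem}[Kahn--Kalai--Linial~\cite{KKL}]\label{thm:kkl}
For every $\eps>0$ there is $C_\eps$ such that every $\A\subseteq\{-1,1\}^n$ with $\mu(\A)\geq1/2$ satisfies $\mu(\A^S)\geq1-\eps$ for some $S$ with $|S|\leq C_\eps n/\log n$.
\end{theorem}

\begin{theorem}[Ajtai--Linial~\cite{AL}; explicit version by Meka~\cite{Meka}]\label{thm:al}
For all large $n$ there is $f:\{-1,1\}^n\to\{0,1\}$ with $2/5\leq\E_\mu f\leq3/5$ and $\Inf_S(f)=O(|S|\log^2n/n)$ for every $S\subseteq[n]$.
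\end{theorem}

Closing the gap between $n/\log n$ and $n/\log^2n$ is a long-standing problem. On general product spaces even a bound of $o(n)$ is recent. Friedgut~\cite{Fri04} conjectured it, and Filmus, Hambardzumyan, Hatami, Hatami and Zuckerman~\cite{FHHHZ} proved it for product measures on $\{0,1\}^n$. Chattopadhyay and Gurumukhani~\cite{CG} resolved the conjecture in 2026, and Friedgut~\cite{Fri26} then obtained the bound $O(n/(\eps\log n))$ for monotone functions on $[0,1]^n$.

Our main theorem shows that the Ajtai--Linial construction is optimal, whatever the players are allowed to announce.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds. Let $n,r\geq2$, let $0<\eps<1$, and let $f:\Omega\to[r]$. Then there are $b\in[r]$ and $S\subseteq[n]$ with
\begin{equation}\label{eq:main}
|S|\leq\frac{Cr^5}{\eps^3}\cdot\frac{n}{\log^2n}
\qquad\text{and}\qquad
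\mu\bigl(f^{-1}(b)^S\bigr)\geq1-\eps.
\end{equation}
\end{theorem}

By Theorem~\ref{thm:al}, the order $n/\log^2n$ is best possible for every $r$ and every $\eps\leq1/3$. For set families, Theorem~\ref{thm:main} says that every $\A\subseteq2^{[n]}$, or else $2^{[n]}\setminus\A$, has a trace of density $1-\eps$ on $n-O_\eps(n/\log^2n)$ points.

Theorem~\ref{thm:kkl} rests on the existence of one variable with influence $\Omega(\Var(f)\log n/n)$, a result extended to product spaces in~\cite{BKKKL}. That estimate is sharp. Our second theorem gains a further factor of $\log n$ per variable by allowing a set of variables.

\begin{theorem}\label{thm:influence}
There is an absolute constant $c>0$ such that the following holds. Let $n\geq2$ and $k\geq1$, give $[2^k]^n$ the uniform measure, and let $\phi:[2^k]^n\to[0,1]$. Then some nonempty $R\subseteq[n]$ with $|R|\leq n^{5/6}$ satisfies
\begin{equation}\label{eq:influence}
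\Inf_R(\phi)\geq c\,|R|\,\Var(\phi)\,\frac{\log^2n}{n}.
\end{equation}
\end{theorem}

Theorem~\ref{thm:al} shows that \eqref{eq:influence} is also sharp. The extra logarithm comes from an isoperimetric estimate. For $w:\{-1,1\}^n\to\mathbb R$, let
$$
\Dir(w)=\frac14\sum_{j=1}^n\E_\mu(w-\sigma_jw)^2,
$$
where $\sigma_j$ flips the $j$-th coordinate. If a set $E$ supports a nonzero function $w$ with $\Dir(w)\leq\Lambda\,\E_\mu w^2$, then the logarithmic Sobolev inequality gives the Faber--Krahn bound $\mu(E)\geq\e^{-2\Lambda}$; see~\cite{Sam}. Passing to a trace divides the exponent by $\log n$.

\begin{theorem}\label{thm:trace}
There is an absolute constant $C_0$ such that the following holds for all large $n$. Suppose that $E\subseteq\{-1,1\}^n$ supports a nonzero function $w$ with $\Dir(w)\leq\Lambda\,\E_\mu w^2$, where $\Lambda\leq n^{1/20}$. Then some $J\subseteq[n]$ with $|J|\leq n^{4/5}$ satisfies
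\begin{equation}\label{eq:trace}
\mu(E^J)\geq\exp\left(-2-\frac{C_0\Lambda}{\log n}\right).
\end{equation}
\end{theorem}

\begin{remark}\label{rem:tribes}
The exponent in \eqref{eq:trace} has the right order. Take $m=\lfloor n/h\rfloor$ disjoint blocks of size $h\leq\log_2n$, put $L=m2^{-h}$, and let $E$ consist of the points having a $1$ in every block. The indicator of $E$ allows $\Lambda=Lh$. For large $n$, every $J$ with $|J|\leq n^{4/5}$ misses at least half of the blocks, so $\mu(E^J)\leq\e^{-L/2}$.

Theorem~\ref{thm:trace} is related to the problem of Kahn and Kalai~\cite{KK} on families with small boundary. Keevash, Lifshitz, Long and Minzer~\cite{KLLM} proved that a family with relative boundary $\Lambda$ has a restriction of measure $\e^{-O(\Lambda)}$ on $O(\Lambda)$ coordinates, uniformly in the bias. We use many more coordinates, and we need the much smaller exponent.
\end{remark}

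\subsection{Cross-intersecting families at the critical sum}

Let $\mu_p$ be the $p$-biased measure on $2^{[n]}$. For an increasing family $\A$, a \emph{random} coalition that votes for inclusion turns $\mu_p(\A)$ into $\mu_q(\A)$ for some $q>p$. The upper-shadow comparisons of Chang, Liu and Liu~\cite[Theorems~1.2 and~1.6]{CLL} give sharp lower bounds for this gain. Theorem~\ref{thm:main} concerns the best coalition, and it has a consequence for the intersection problem solved in that paper.

Families $\A_1,\ldots,\A_r\subseteq2^{[n]}$ are \emph{$r$-cross-intersecting} if every choice of one member from each has a common element. When $\sum_iq_i=r-1$, the critical-sum coupling of~\cite[Lemma~4.2]{CLL} shows that $\mu_{q_i}(\A_i)\leq q_i$ for some $i$. Equality holds for a common star, which disappears when one point is deleted. However, for $r=2$ and $q_1=q_2=1/2$, every increasing family of measure $1/2$ is extremal together with its dual~\cite[Theorem~1.9]{CLL}. We determine how many points must be deleted in general.

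\begin{corollary}\label{cor:cross}
Let $n,r\geq2$ and $0<\eps<1$, and let $q_1,\ldots,q_r\in[0,1]$ have sum $r-1$. If $\A_1,\ldots,\A_r\subseteq2^{[n]}$ are $r$-cross-intersecting, then there are $i\in[r]$ and $S\subseteq[n]$ with $|S|\leq Cr^5\eps^{-3}n/\log^2n$ such that
$$
\mu_{q_i}\bigl(\{A\subseteq[n]:A\setminus S\in\A_i\}\bigr)\leq\eps.
$$
The order $n/\log^2n$ is best possible for $r=2$, $q_1=q_2=1/2$ and $\eps\leq1/3$.
\end{corollary}

\subsection{Outline of the proof}

\paragraph{Proof strategy for Theorem~\ref{thm:main}.}
The greedy proof of Theorem~\ref{thm:kkl} cannot be repeated with Theorem~\ref{thm:influence}. The set $R$ may be able to push $f$ in only one direction, and successive sets may undo each other on a small part of the space.

We use couplings instead. A \emph{link} between two distributions couples points $x$ and $y$ that agree outside $S\cup S'$, where $S$ is independent of $x$ and $S'$ is independent of $y$. Links can be reversed and composed. Starting from a dense set, we minimize the variance of the final density plus a multiple of $\E(|S|+|S'|)$. At the minimum every coalition has small influence on the final density, which is therefore nearly constant by Theorem~\ref{thm:influence}. So every dense set has a cheap link to an almost uniform distribution. If Theorem~\ref{thm:main} failed, we could glue $r$ such links and obtain a point at which $f$ takes none of its values.

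For Theorem~\ref{thm:influence}, we may assume that the total influence is at most $c\Var(\phi)\log^2n$. Then some smoothed derivative of $\phi$ is large on a set with $\Lambda=O(c\log^2n)$. By Theorem~\ref{thm:trace}, this set has a trace of density at least $n^{-O(c)}$.

\paragraph{Proof strategy for Theorem~\ref{thm:trace}.}
We eliminate coordinates from the indicator of $E$, either by averaging, which is free, or by maximizing, which has a small price. We then minimize an energy in which the Dirichlet form has weight $C_0/\log n$, and show that the minimizer has a negligible Dirichlet form.

The main step is Proposition~\ref{prop:decomposition}. Given a distribution on the cube, discard a fraction $O(1/\log n)$ of the coordinates. This makes the conditional biases of the others vary slowly. Next, reveal a sparse random sample of the biased coordinates. The sample adds little to the Dirichlet form. By the logarithmic Sobolev inequality it also carries little information, so it must predict most of the biased coordinates with polynomially large probability. Maximizing over the predicted coordinates then removes most of the Dirichlet form.

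Revealing a few samples to make the next one predictable is a form of the pinning argument of Montanari~\cite{Mon} and Raghavendra and Tan~\cite{RT}. Decompositions of measures by their gradients were developed by Eldan~\cite{Eld} and Austin~\cite{Aus}. Falik and Samorodnitsky~\cite{FS} derived the Kahn--Kalai--Linial theorem from the logarithmic Sobolev inequality.

\medskip\noindent\emph{Organization.}
Section~\ref{sec:pre} contains notation and elementary estimates. Section~\ref{sec:trace} deduces Theorem~\ref{thm:trace} from Proposition~\ref{prop:decomposition}. Section~\ref{sec:coalition} proves Theorems~\ref{thm:influence} and~\ref{thm:main} and Corollary~\ref{cor:cross}. The proposition is proved in Section~\ref{sec:decomposition}, and Section~\ref{sec:concluding} lists some remaining questions.

\section{Preliminaries}\label{sec:pre}

For $X\subseteq[n]$, let $Q_X=\{-1,1\}^X$, with uniform measure $\mu$. For $w:Q_X\to\mathbb R$, put
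$$
\partial_jw=\tfrac12x_j(w-\sigma_jw),\qquad
\Dir_j(w)=\E_\mu(\partial_jw)^2,\qquad
\mathrm L=\tfrac12\sum_{j\in X}(\mathrm{Id}-\sigma_j).
$$
Then $\Dir(w)=\sum_j\Dir_j(w)=\E_\mu[w\,\mathrm Lw]=\sum_S|S|\widehat w(S)^2$. The noise operator $\mathrm T_\tau=\e^{-\tau\mathrm L}$ averages over independent random flips of the coordinates. If $W\subseteq X$, then $w_W$ is the function on $Q_W$ obtained by averaging over the coordinates outside $W$.

For $G\geq0$, write $\Ent(G)=\E_\mu[G\log G]-\E_\mu G\log\E_\mu G$. We use the logarithmic Sobolev inequality of Gross~\cite{Gross}:
\begin{equation}\label{eq:lsi}
\Ent(G)\leq2\,\Dir(\sqrt G).
\end{equation}
The triangle inequality in $L^2(Q_{X\setminus W})$ gives
\begin{equation}\label{eq:marginal}
\Dir\bigl(\sqrt{G_W}\bigr)\leq\sum_{j\in W}\Dir_j\bigl(\sqrt G\bigr).
\end{equation}

\subsection{Conditional biases}

Let $\nu$ be a distribution on $Q_X$ with a positive density $F$ with respect to $\mu$. Define
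$$
m_j=\E_\nu[x_j\mid x_{X\setminus\{j\}}],\qquad
A(\nu)=\sum_{j\in X}\E_\nu m_j^2,\qquad
s(\nu)=\sum_{j\in X}\E_\nu|m_j|.
$$

\begin{lemma}\label{lem:bias}
With this notation, the following hold.
\begin{enumerate}[label={\rm(\roman*)}]
\item $\E_\nu|m_j|=\frac12\E_\mu|F-\sigma_jF|$.
\item $(\sqrt F-\sigma_j\sqrt F)^2\leq2\max\{F,\sigma_jF\}\,m_j^2$, and $\Dir(\sqrt F)\geq A(\nu)/4$.
\item For $\psi:Q_X\to(0,\infty)$ and $W\subseteq X$,
$$
\E_\nu\log\psi_W\geq\E_\nu\log\psi-\sum_{j\in X\setminus W}\E_\nu m_j^2.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\bar F=(F+\sigma_jF)/2$, so that $F=\bar F(1+x_jm_j)$. This gives (i). It also gives
$$
\bigl(\sqrt F-\sigma_j\sqrt F\bigr)^2=2\bar F\Bigl(1-\sqrt{1-m_j^2}\Bigr),
$$
which lies between $\bar Fm_j^2$ and $2\bar Fm_j^2$. This proves (ii).

For (iii), fix $x_W$. By Jensen's inequality, $\log\psi_W$ is at least $\E_\nu[\log\psi\mid x_W]$ minus the relative entropy of $\nu(\,\cdot\mid x_W)$ with respect to the uniform measure. By the chain rule and convexity, the mean of this relative entropy is at most $\sum_{j\notin W}\E_\nu d(m_j)$, where
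$$
d(m)=\tfrac{1+m}2\log(1+m)+\tfrac{1-m}2\log(1-m)\leq m^2.\qedhere
$$
\end{proof}

\subsection{Auxiliary inequalities}

For distributions $P,P'$ on a finite set, let $H^2(P,P')=\sum_\xi\bigl(\sqrt{P(\xi)}-\sqrt{P'(\xi)}\bigr)^2$.

\begin{lemma}\label{lem:hellinger}
Let $W\subseteq[n]$. For $u\in[-1,1]^W$, let $P_u$ be the distribution on $W\cup\{0\}$ that gives mass $u_j^2/(2n)$ to each $j\in W$ and the remaining mass to $0$. Then for every integer $l\geq0$,
$$
H^2\bigl(P_u^{\otimes l},P_{u'}^{\otimes l}\bigr)\leq\frac ln\sum_{j\in W}(u_j-u_j')^2.
$$
\end{lemma}

\begin{proof}
Since $1-H^2/2$ is multiplicative under products, it suffices to treat $l=1$. The points of $W$ contribute at most $\|u-u'\|_2^2/(2n)$. Put $a=\|u\|_2^2/(2n)$ and $a'=\|u'\|_2^2/(2n)$. Both are at most $1/2$, so the point $0$ contributes
$$
\bigl(\sqrt{1-a}-\sqrt{1-a'}\bigr)^2\leq\bigl(\sqrt a-\sqrt{a'}\bigr)^2\leq\frac{\|u-u'\|_2^2}{2n}.\qedhere
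$$
\end{proof}

The next lemma is the standard compression from~\cite{BL,BKKKL}.

\begin{lemma}\label{lem:sorting}
For every $\phi:[2^k]^n\to[0,1]$ there is a function $\phi^*$ with the same distribution that is nondecreasing in each coordinate and satisfies $\Inf_R(\phi^*)\leq\Inf_R(\phi)$ for all $R$.
\end{lemma}

\begin{proof}
For $j=1,\ldots,n$ in turn, sort the values on each line in direction $j$. Sorting preserves pointwise inequalities between parallel lines, so the final function is nondecreasing in each coordinate. We have
$$
\Inf_R(\phi)=\int_0^1\Bigl(\mu\bigl(\{\phi>u\}^R\bigr)+\mu\bigl(\{\phi<u\}^R\bigr)-1\Bigr)\,du.
$$
If $j\in R$, sorting does not change the two sets in the integrand. If $j\notin R$, then on a line in direction $j$ each of them is a union of level sets taken from parallel lines. Sorting keeps the sizes of these level sets and makes them nested, so their union cannot grow.
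\end{proof}

\section{Dense traces}\label{sec:trace}

Throughout this section and Section~\ref{sec:decomposition}, $n$ is large and
$$
C_0=2\cdot10^7,\qquad t=\frac{C_0}{\log n}\leq1.
$$

\subsection{Decomposing a distribution}

The following proposition is the main estimate. Its proof is given in Section~\ref{sec:decomposition}.

\begin{proposition}\label{prop:decomposition}
Let $X\subseteq[n]$, let $x$ have distribution $\nu$ on $Q_X$ with positive density, and let $\gamma>0$. Put $A=A(\nu)$ and $s=s(\nu)$. Then there are a set $W\subseteq X$, a finitely valued random variable $\theta$ defined jointly with $x$, and sets $J_\theta\subseteq W$ such that
\begin{enumerate}[label={\rm(\roman*)}]
\item $\sum_{j\in X\setminus W}\E_\nu m_j^2\leq tA/20$;
\item $\E|J_\theta|\leq A/\gamma$;
\item $\E\,\Dir(\sqrt{F_\theta})\leq A/10+4sn^{1/20}\sqrt\gamma$,
\end{enumerate}
where $F_\theta$ is the conditional density of $x_{W\setminus J_\theta}$ given $\theta$.
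\end{proposition}

\subsection{The gradient of a ground state}

To apply the proposition we need a bound on $s(\nu)$. It comes from the following form of Kato's inequality.

\begin{lemma}\label{lem:ground}
Let $V:Q_X\to[-M,0]$, and suppose that $w$ minimizes $t\Dir(w)-\E_\mu[w^2V]$ among nonnegative functions with $\E_\mu w^2=1$. Then $w>0$, and the distribution $\nu$ with density $w^2$ satisfies
$$
t\,\E_\nu|m_j|\leq4\,\E_\nu(\sigma_jV-V)_++M\Dir_j(w)
$$
for every $j\in X$.
\end{lemma}

\begin{proof}
Since $\Dir(|g|)\leq\Dir(g)$ for all $g$, the function $w$ is a minimizer among all real functions of norm $1$. Hence $t\mathrm Lw=(V+\kappa)w$ for some constant $\kappa$. At a zero of $w$ this equation forces $w$ to vanish at all neighbours, so $w>0$.

Put $u=\sigma_jw$. Then $t\mathrm Lu=(\sigma_jV+\kappa)u$, and therefore
\begin{equation}\label{eq:wronskian}
(V-\sigma_jV)uw=t(u\,\mathrm Lw-w\,\mathrm Lu)=\frac t2\sum_{i\in X}h_i,
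\end{equation}
where
$$
h_i=w\,\sigma_iu-u\,\sigma_iw=u\,(\sigma_iu)\left(\frac wu-\sigma_i\frac wu\right).
$$
Let $\chi=\sgn(w/u-1)$. We have $\sigma_ih_i=-h_i$, and $\chi$ is a nondecreasing function of $w/u$. Thus
$$
\E_\mu[\chi h_i]=\tfrac12\E_\mu[(\chi-\sigma_i\chi)h_i]\geq0.
$$
Moreover, $\chi h_j=|w^2-u^2|$. Multiply \eqref{eq:wronskian} by $\chi$, take expectations, and use Lemma~\ref{lem:bias}(i). This gives
$$
t\,\E_\nu|m_j|\leq\E_\mu\bigl[uw\,|V-\sigma_jV|\bigr].
$$
Now $uw\leq2\min\{u,w\}^2+\frac14(w-u)^2$. By symmetry under $\sigma_j$, the first term contributes at most $4\E_\mu[w^2(\sigma_jV-V)_+]$. The second contributes at most $M\Dir_j(w)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:trace}}

\begin{proof}
Put $\lambda=n^{-3/4}$ and $M=t\Lambda+2$. Let $\psi_0$ be equal to $1$ on $E$ and to $\e^{-M}$ elsewhere. A \emph{reduction} $(X,J,\psi)$ is obtained from $\psi_0$ by eliminating the coordinates outside $X$ one at a time, in some order. Those in $J\subseteq[n]\setminus X$ are eliminated by taking a maximum, and the others by averaging. Thus $\psi:Q_X\to[\e^{-M},1]$. Moving a maximum inside an average can only increase the result, so
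\begin{equation}\label{eq:reduction}
\E_\mu\psi\leq\mu(E^J)+\e^{-M}.
\end{equation}
Choose a reduction and a function $w\geq0$ on $Q_X$ with $\E_\mu w^2=1$ so as to minimize
$$
\mathcal H=t\Dir(w)-\E_\mu[w^2\log\psi]+\lambda|J|.
$$
The minimum exists because there are finitely many reductions. The trivial reduction, with the normalized absolute value of the function in the hypothesis, gives $\mathcal H\leq t\Lambda$. Put $V=\log\psi$. By Lemma~\ref{lem:ground}, $w>0$. Let $\nu$ have density $w^2$, and write $A=A(\nu)$ and $s=s(\nu)$.

\medskip
\noindent\textbf{Step 1: A bound for $s$.}
Fix $j\in X$. Eliminate $j$ by taking a maximum, and replace $w^2$ by its marginal on $X\setminus\{j\}$. By \eqref{eq:marginal} and minimality,
$$
t\Dir_j(w)+\E_\nu(\sigma_jV-V)_+\leq\lambda.
$$
Lemma~\ref{lem:ground} gives $t\,\E_\nu|m_j|\leq4\lambda+M\lambda/t$. Hence
\begin{equation}\label{eq:s-bound}
s\leq5n\lambda M/t^2.
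\end{equation}

\medskip
\noindent\textbf{Step 2: A bound for $A$.}
Apply Proposition~\ref{prop:decomposition} with $\gamma=20\lambda/t$. For each value of $\theta$, average $\psi$ over $X\setminus W$ and then maximize over $J_\theta$. Call the result $\psi_\theta$, and let $\mathcal H_\theta$ be the energy of this reduction with the function $\sqrt{F_\theta}$. Since $\psi_\theta\geq\psi_W$, Lemma~\ref{lem:bias}(iii) and part (i) of the proposition give
$$
\E\,\E_\mu[F_\theta\log\psi_\theta]\geq\E_\nu\log\psi_W\geq\E_\nu\log\psi-\frac{tA}{20}.
$$
Using parts (ii) and (iii), and $\Dir(w)\geq A/4$, we obtain
$$
0\leq\E\mathcal H_\theta-\mathcal H
\leq t\left(\frac A{10}+4sn^{1/20}\sqrt\gamma-\frac A4\right)+\frac{tA}{20}+\frac{\lambda A}\gamma
=t\left(4sn^{1/20}\sqrt\gamma-\frac A{20}\right).
$$
Together with \eqref{eq:s-bound} and $M\leq n^{1/20}+2$, this yields
$$
A=O\bigl(Mt^{-5/2}n^{21/20}\lambda^{3/2}\bigr)=O\bigl(n^{-1/40}\log^{5/2}n\bigr).
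$$
In particular, $A\leq1$.

\medskip
\noindent\textbf{Step 3: The trace.}
The three terms of $\mathcal H$ are nonnegative, so each is at most $t\Lambda$. Hence $|J|\leq t\Lambda/\lambda\leq n^{4/5}$. Lemma~\ref{lem:bias}(iii) with $W=\varnothing$ gives
$$
\log\E_\mu\psi\geq\E_\nu\log\psi-A\geq-t\Lambda-1.
$$
By \eqref{eq:reduction}, $\mu(E^J)\geq\e^{-t\Lambda-1}-\e^{-t\Lambda-2}\geq\e^{-t\Lambda-2}$.
\end{proof}

\section{Proofs of the coalition theorems}\label{sec:coalition}

\subsection{Proof of Theorem~\ref{thm:influence}}

We first treat functions on the cube with small total influence.

\begin{proposition}\label{prop:cube}
Let $n$ be large, and let $\phi:\{-1,1\}^n\to[0,1]$ be nonconstant. If
$$
\sum_{j=1}^n\E_\mu|\partial_j\phi|\leq\frac{\Var(\phi)\log^2n}{20C_0},
$$
then some $R\subseteq[n]$ with $|R|\leq2n^{4/5}$ satisfies $\Inf_R(\phi)\geq n^{-1/10}$.
\end{proposition}

\begin{proof}
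Put $K=\sum_j\E_\mu|\partial_j\phi|$, $v=\Var(\phi)$ and $\Lambda=K/v$. Since $|\partial_j\phi|\leq1/2$, we have $\Dir(\phi)\leq K/2$. For $i\in[n]$ and $\tau\geq0$, let
$$
g_{i,\tau}=\partial_i\mathrm T_\tau\phi=\e^{-\tau}\mathrm T_\tau\partial_i\phi.
$$
The Fourier expansion gives
$$
\int_0^\infty\sum_i\E_\mu g_{i,\tau}^2\,d\tau=\frac v2,
\qquad
\int_0^\infty\sum_i\Dir(g_{i,\tau})\,d\tau=\frac{\Dir(\phi)-v}2\leq\frac K4.
$$
Also $\int_0^\infty\sum_i\E_\mu|g_{i,\tau}|\,d\tau\leq K$, because $\mathrm T_\tau$ is a contraction in $L^1$.

Put $\beta=1/(8\Lambda)$ and $w_{i,\tau}=(|g_{i,\tau}|-\beta)_+$. Then $w_{i,\tau}^2\geq g_{i,\tau}^2-2\beta|g_{i,\tau}|$ and $\Dir(w_{i,\tau})\leq\Dir(g_{i,\tau})$. Consequently,
$$
\int_0^\infty\sum_i\E_\mu w_{i,\tau}^2\,d\tau\geq\frac v4,
\qquad
\int_0^\infty\sum_i\Dir(w_{i,\tau})\,d\tau\leq\frac{\Lambda v}4.
$$
Hence there are $i$ and $\tau$ for which $w_{i,\tau}\neq0$ and $\Dir(w_{i,\tau})\leq\Lambda\,\E_\mu w_{i,\tau}^2$. Apply Theorem~\ref{thm:trace} to $E=\{|g_{i,\tau}|>\beta\}$. We obtain $J$ with $|J|\leq n^{4/5}$ and $\mu(E^J)\geq\e^{-2}n^{-1/20}$.

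Let $R=J\cup\{i\}$. Since $2|\partial_i\phi|\leq\osc_R\phi$, the function $\mathrm T_\tau\osc_R\phi$ is at least $2\beta$ on $E$. It does not depend on the coordinates in $R$, so the same bound holds on $E^J$. Therefore
$$
\Inf_R(\phi)=\E_\mu\mathrm T_\tau\osc_R\phi\geq2\beta\,\mu(E^J)\geq n^{-1/10}.\qedhere
$$
\end{proof}

To pass to larger alphabets we use binary digits, as in~\cite{BKKKL}.

\begin{proof}[Proof of Theorem~\ref{thm:influence}]
By Lemma~\ref{lem:sorting}, we may assume that $\phi$ is nondecreasing in each coordinate. Put $v=\Var(\phi)$ and $K=\sum_j\Inf_{\{j\}}(\phi)$. Writing each coordinate in binary makes $\phi$ a function on a cube of dimension $nk$. Let $\partial_{j,h}$ be the derivative in the $h$-th most significant digit of coordinate $j$.

On a line in direction $j$, the first $h-1$ digits define $2^{h-1}$ intervals. The mean of $|\partial_{j,h}\phi|$ on such an interval is at most half the increase of $\phi$ across it. These increases add up to at most $\osc_{\{j\}}\phi$. Thus
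\begin{equation}\label{eq:digits}
\E_\mu|\partial_{j,h}\phi|\leq2^{-h}\,\Inf_{\{j\}}(\phi).
\end{equation}
In particular, $v\leq\Dir(\phi)\leq K$.

If $K\geq cv\log^2n$, then a single coordinate satisfies \eqref{eq:influence}. Suppose instead that $K<cv\log^2n$. Then $\log^2n>1/c$, so by choosing $c\leq1/(40C_0)$ small enough we may assume that $n$ is large.

Put $k'=\min\{k,\lceil2\log_2n\rceil\}$, and let $\phi'$ be the average of $\phi$ over all digits with $h>k'$. It is a function of $n'=nk'$ bits. By \eqref{eq:digits},
$$
v-\Var(\phi')\leq\sum_j\sum_{h>k'}\E_\mu(\partial_{j,h}\phi)^2\leq\frac K{n^2}\leq\frac v2,
\qquad
\sum_j\sum_{h\leq k'}\E_\mu|\partial_{j,h}\phi'|\leq K.
$$
Proposition~\ref{prop:cube} therefore applies to $\phi'$ in dimension $n'$ and gives a nonempty set $R'$ of digits. Let $R$ be the set of coordinates to which these digits belong. Then
$$
|R|\leq2(n')^{4/5}\leq n^{5/6},
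\qquad
\Inf_R(\phi)\geq\Inf_{R'}(\phi')\geq(n')^{-1/10}\geq n^{-1/9}.
$$
Hence $\Inf_R(\phi)\geq|R|n^{-17/18}$, which implies \eqref{eq:influence} for large $n$.
\end{proof}

\subsection{Links}

In this subsection $\Omega=[2^k]^n$, with uniform measure $\mu$. A \emph{link} from a density $\rho$ to a density $\rho'$ is a random quadruple $(x,y,S,S')$, with $x,y\in\Omega$ and $S,S'\subseteq[n]$, such that
\begin{itemize}
\item $x$ has density $\rho$, $y$ has density $\rho'$, and $x\sim_{S\cup S'}y$;
\item $S$ is independent of $x$, and $S'$ is independent of $y$.
\end{itemize}
Its \emph{cost} is $\E(|S|+|S'|)$. The quadruple $(y,x,S',S)$ is a link from $\rho'$ to $\rho$ of the same cost.

\begin{lemma}\label{lem:links}
\begin{enumerate}[label={\rm(\roman*)}]
\item Links from $\rho$ to $\rho'$ and from $\rho'$ to $\rho''$ can be composed to give a link from $\rho$ to $\rho''$ whose cost is at most the sum of their costs.
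\item Let $\pi:\Omega\to\Omega$ satisfy $\pi(x)\sim_Rx$ for all $x$, and put $g_\pi(y)=|\pi^{-1}(y)|-1$. If $\rho\geq\zeta\geq\xi>0$, then there is a link from $\rho$ to $\rho+\xi g_\pi$ of cost $\xi|R|/\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let the links be $(x,y,S_1,S_1')$ and $(y,z,S_2,S_2')$, and make them conditionally independent given $y$. Since $S_2$ is independent of $y$, it is independent of $(x,S_1)$. Hence $S_1\cup S_2$ is independent of $x$. Similarly, $S_1'\cup S_2'$ is independent of $z$.

For (ii), sample $x$ with density $\rho$ and put $S'=\varnothing$. Independently, let $S=R$ with probability $\xi/\zeta$, and let $S=\varnothing$ otherwise. In the first case put $y=\pi(x)$ with probability $\zeta/\rho(x)$. In all remaining cases put $y=x$. This moves mass $\xi\mu(\{x\})$ from each $x$ to $\pi(x)$.
\end{proof}

\begin{proposition}\label{prop:link}
Let $0<\eps,\zeta<1$, and let $\G\subseteq\Omega$ satisfy $\mu(\G)\geq\eps$. There is a link $(x,y,S,S')$ of cost at most $n/(c\eps^2\zeta^3\log^2n)$ with the following properties. The density of $x$ is at most $1/\eps$, we have $\Pr[x\notin\G]\leq\zeta$, and the distribution of $y$ is within total variation distance $\zeta$ of $\mu$.
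\end{proposition}

\begin{proof}
Put
$$
\rho_0=(1-\zeta)\frac{\mathbf 1_\G}{\mu(\G)}+\zeta,
\qquad
M=\frac n{c\eps\zeta^3\log^2n}.
$$
Then $\zeta\leq\rho_0\leq1/\eps$. Consider all links from $\rho_0$ to densities $\rho$ with $\zeta\leq\rho\leq1/\eps$. Their distributions form a nonempty compact set. Choose one that minimizes
$$
\Var(\rho)+\frac{\text{cost}}M.
$$
Comparison with the trivial link shows that its cost is at most $M\Var(\rho_0)\leq M/\eps$. It remains to prove that $\rho$ is nearly constant.

Fix $R\subseteq[n]$. First let $\pi(x)$ be a minimizer of $\rho$ on $\{y:y\sim_Rx\}$, with $\pi(x)=x$ whenever $x$ is itself a minimizer. Passing from $\rho$ to $\rho+\xi g_\pi$ moves mass only to points of strictly smaller density. Thus the bounds $\zeta$ and $1/\eps$ are preserved for small $\xi>0$. By Lemma~\ref{lem:links}, we can extend our link to $\rho+\xi g_\pi$ at an extra cost of at most $\xi|R|/\zeta$. Since
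$$
\Var(\rho+\xi g_\pi)=\Var(\rho)+2\xi\,\E_\mu[\rho\circ\pi-\rho]+O(\xi^2),
$$
minimality gives
\begin{equation}\label{eq:down}
2\,\E_\mu\Bigl[\rho(x)-\min_{y\sim_Rx}\rho(y)\Bigr]\leq\frac{|R|}{\zeta M}.
\end{equation}
Next let $\pi(x)$ be a maximizer, with the same convention. Passing to $\rho-\xi g_\pi$ again moves mass only to points of strictly smaller density, so the bounds are preserved for small $\xi$. Lemma~\ref{lem:links}(ii) gives a link from $\rho-\xi g_\pi$ to $\rho$, and we extend our link by its reverse. This gives
\begin{equation}\label{eq:up}
2\,\E_\mu\Bigl[\max_{y\sim_Rx}\rho(y)-\rho(x)\Bigr]\leq\frac{|R|}{\zeta M}.
\end{equation}
Adding \eqref{eq:down} and \eqref{eq:up}, we find that $\Inf_R(\rho)\leq|R|/(\zeta M)$ for every $R$. Theorem~\ref{thm:influence}, applied to $\eps\rho$, now yields
$$
\Var(\rho)\leq\frac n{c\eps\zeta M\log^2n}=\zeta^2.
$$
Hence $\E_\mu|\rho-1|\leq\zeta$.
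\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:cross}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\A_b=f^{-1}(b)$.

\medskip
\noindent\textbf{Case 1: $\Omega=[2^k]^n$ with the uniform measure.}
Put
$$
\zeta=\frac1{4r},\qquad
\Gamma=\frac n{c\eps^2\zeta^3\log^2n},\qquad
\lambda=\frac\eps{4r^2\Gamma}.
$$
For each $b\in[r]$, choose $S_b^*$ to maximize $\mu(\A_b^S)-\lambda|S|$. Then $|S_b^*|\leq1/\lambda$, which is the size bound in \eqref{eq:main} with $C=256/c$. Let $\G_b=\Omega\setminus\A_b^{S_b^*}$. By maximality,
\begin{equation}\label{eq:resilient}
\mu\bigl(\G_b\cap(\Omega\setminus\G_b)^U\bigr)
=\mu\bigl(\A_b^{S_b^*\cup U}\bigr)-\mu\bigl(\A_b^{S_b^*}\bigr)\leq\lambda|U|
\end{equation}
for every $U\subseteq[n]$. Suppose, for a contradiction, that $\mu(\G_b)>\eps$ for all $b$. We shall find a point in $\G_1\cap\cdots\cap\G_r$. This is impossible, since no point $z$ belongs to $\G_{f(z)}$.

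Let $(x_b,y_b,S_b,S_b')$ be the link given by Proposition~\ref{prop:link} for $\G_b$. Couple each $y_b$ optimally with one uniform point, so that $y_1=\cdots=y_r$ with probability at least $1-r\zeta$. Given $y_1,\ldots,y_r$, sample the triples $(x_b,S_b,S_b')$ independently, each from its conditional distribution given $y_b$. Each $S_a'$ is independent of $y_a$, so the sets $S_a'$ with $a\neq b$ are jointly independent of $(x_b,S_b)$. It follows that
$$
U_b=S_b\cup\bigcup_{a\neq b}S_a'
$$
is independent of $x_b$, and $\E|U_b|\leq r\Gamma$. The density of $x_b$ is at most $1/\eps$, so \eqref{eq:resilient} gives
$$
\Pr\bigl[x_b\in\G_b\cap(\Omega\setminus\G_b)^{U_b}\bigr]\leq\frac{\lambda r\Gamma}\eps=\frac1{4r}.
$$
By a union bound, with probability at least $1-2r\zeta-1/4>0$ the following all hold: the points $y_b$ have a common value $y$, and for every $b$, every point $z\sim_{U_b}x_b$ lies in $\G_b$.

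Fix such an outcome. Define $z_j=(x_b)_j$ if $b$ is the only index with $j\in S_b'$, and $z_j=y_j$ if there is no such unique index. Let $j\notin U_b$. If $j\in S_b'$, then $z_j=(x_b)_j$ by definition. Otherwise $j$ lies in no $S_a'$ and not in $S_b$, so $z_j=y_j=(x_b)_j$. Thus $z\sim_{U_b}x_b$, and $z\in\G_b$ for every $b$. This is the required contradiction.

\medskip
\noindent\textbf{Case 2: General product spaces.}
The sets $\A_b^S$ are analytic, and hence measurable. For each $j$, sample $2^k$ independent points $\omega_j(1),\ldots,\omega_j(2^k)$ from $\Omega_j$. This defines a map $\omega:[2^k]^n\to\Omega$. For each of the finitely many pairs $(b,S)$, the density of $\omega^{-1}(\A_b^S)$ has mean $\mu(\A_b^S)$ and variance at most $n2^{-k}$. Moreover,
$$
\bigl(\omega^{-1}(\A_b)\bigr)^S\subseteq\omega^{-1}(\A_b^S).
$$
Apply Case~1 to $f\circ\omega$ and let $k\to\infty$.
\end{proof}

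\begin{proof}[Proof of Corollary~\ref{cor:cross}]
Replacing the families by their upward closures, we may assume that they are increasing. We use the coupling from~\cite[Lemma~4.2]{CLL}. Give each $j\in[n]$ an independent label in $[r]$, equal to $i$ with probability $1-q_i$. Let $X_i$ be the set of elements whose label is not $i$. Then $X_i$ has distribution $\mu_{q_i}$, and $\bigcap_iX_i=\varnothing$ for every labelling. Hence we may define $f$ to be the least $i$ with $X_i\notin\A_i$.

By Theorem~\ref{thm:main}, there are $i$ and $S$ such that, with probability at least $1-\eps$, the labels in $S$ can be changed so that $X_i\notin\A_i$. Since $\A_i$ is increasing, this implies $X_i\setminus S\notin\A_i$.

For sharpness, apply Lemma~\ref{lem:sorting} to the function in Theorem~\ref{thm:al}. This gives an increasing family $\A_1$, which is cross-intersecting with $\A_2=\{B:[n]\setminus B\notin\A_1\}$. For $i\in\{1,2\}$ and every $S$, the measure in the corollary is at least $2/5-O(|S|\log^2n/n)$.
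\end{proof}

\section{The decomposition}\label{sec:decomposition}

\begin{proof}[Proof of Proposition~\ref{prop:decomposition}]
If $A=0$, then $\nu$ is uniform and we may take $W=X$, $\theta$ constant and $J_\theta=\varnothing$. Assume that $A>0$, and put
$$
\delta=\frac t{40},\qquad
N=\left\lceil\frac{4000n}{\log n}\right\rceil,\qquad
\eta=\frac N{2n},\qquad
\ell=\frac{\log n}{10}.
$$
For large $n$,
\begin{equation}\label{eq:parameters}
\eta\leq\frac\delta{160}\qquad\text{and}\qquad\eta\ell\geq200.
\end{equation}

\medskip
\noindent\textbf{Step 1: Discarding coordinates.}
For $W\subseteq X$ and $j\in X$, let $m_j^W=\E_\nu[x_j\mid x_{W\setminus\{j\}}]$, and put
$$
B(W)=\sum_{\substack{i,j\in W\\i\neq j}}\E_\nu\bigl(m_j^W-m_j^{W\setminus\{i\}}\bigr)^2.
$$
Let $W_\tau$ omit each element of $X$ independently with probability $\tau$, and define the polynomial
$$
\alpha(\tau)=\E\sum_{j\in X}\E_\nu\bigl(m_j^{W_\tau}\bigr)^2.
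$$
Then $\alpha(0)=A$ and $\alpha\geq0$. Differentiating, and using the orthogonality of martingale increments, we get
$$
-\alpha'(\tau)=\E\sum_{\substack{i,j\in X\\i\neq j}}\E_\nu\bigl(m_j^{W_\tau\cup\{i\}}-m_j^{W_\tau\setminus\{i\}}\bigr)^2\geq\E B(W_\tau).
$$
By the mean value theorem, some $\tau\in[0,\delta]$ has $\E B(W_\tau)\leq A/\delta$. For this $\tau$, the mean of $\sum_{j\notin W_\tau}\E_\nu m_j^2$ is at most $\delta A$. Hence we can fix $W$ with
\begin{equation}\label{eq:W}
\sum_{j\in X\setminus W}\E_\nu m_j^2\leq2\delta A,
\qquad
B(W)\leq\frac{2A}\delta.
\end{equation}
The first inequality is (i).

From now on we work on $Q_W$. Let $G$ be the density of $x_W$, and write $u_j=m_j^W$ for $j\in W$. These are the conditional biases of $x_W$. Since $u_j=\E_\nu[m_j\mid x_{W\setminus\{j\}}]$, Jensen's inequality gives
\begin{equation}\label{eq:u}
\sum_{j\in W}\E_\nu u_j^2\leq A,
\qquad
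\sum_{j\in W}\E_\nu|u_j|\leq s.
\end{equation}
The function $u_j$ does not depend on $x_j$. For $i\neq j$, the function $m_j^{W\setminus\{i\}}$ does not depend on $x_i$, so
$$
(u_j-\sigma_iu_j)^2\leq2\bigl(u_j-m_j^{W\setminus\{i\}}\bigr)^2+2\sigma_i\Bigl[\bigl(u_j-m_j^{W\setminus\{i\}}\bigr)^2\Bigr].
$$
Consequently,
\begin{equation}\label{eq:smooth}
\sum_{i,j\in W}\E_\mu\bigl[\min\{G,\sigma_iG\}(u_j-\sigma_iu_j)^2\bigr]\leq4B(W)\leq\frac{8A}\delta.
\end{equation}

\medskip
\noindent\textbf{Step 2: Sampling biased coordinates.}
Given $x$, let $\xi_1,\ldots,\xi_N$ be independent samples from the distribution $P_{u(x)}$ of Lemma~\ref{lem:hellinger}. Fix $0\leq l\leq N$, put $\theta=(\xi_1,\ldots,\xi_l)$, and let $p_\theta(x)$ be the conditional probability of a value $\theta$ given $x_W$. We claim that for any sets $J_\theta\subseteq W$,
\begin{equation}\label{eq:pieces}
\sum_\theta\sum_{i\in W\setminus J_\theta}\Dir_i\bigl(\sqrt{Gp_\theta}\bigr)
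\leq2\,\E\sum_{i\in W\setminus J_\theta}u_i^2+\frac A{20}.
\end{equation}
Consider an edge $\{x,x'\}$ in direction $i$, with $G(x)\geq G(x')$. By Lemma~\ref{lem:bias}(ii),
\begin{align*}
\Bigl(\sqrt{G(x)p_\theta(x)}-\sqrt{G(x')p_\theta(x')}\Bigr)^2
&\leq2p_\theta(x)\Bigl(\sqrt{G(x)}-\sqrt{G(x')}\Bigr)^2+2G(x')\Bigl(\sqrt{p_\theta(x)}-\sqrt{p_\theta(x')}\Bigr)^2\\
&\leq4G(x)p_\theta(x)u_i(x)^2+2G(x')\Bigl(\sqrt{p_\theta(x)}-\sqrt{p_\theta(x')}\Bigr)^2.
\end{align*}
Summing over the edges in direction $i$ gives
$$
\Dir_i\bigl(\sqrt{Gp_\theta}\bigr)
\leq2\,\E_\mu[Gp_\theta u_i^2]
+\tfrac12\E_\mu\Bigl[\min\{G,\sigma_iG\}\bigl(\sqrt{p_\theta}-\sigma_i\sqrt{p_\theta}\bigr)^2\Bigr].
$$
The first terms add up to the first term on the right of \eqref{eq:pieces}. By Lemma~\ref{lem:hellinger},
$$
\sum_\theta\bigl(\sqrt{p_\theta}-\sigma_i\sqrt{p_\theta}\bigr)^2\leq2\eta\sum_{j\in W}(u_j-\sigma_iu_j)^2.
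$$
By \eqref{eq:smooth} and \eqref{eq:parameters}, the second terms therefore add up to at most $8\eta A/\delta\leq A/20$. This proves \eqref{eq:pieces}.

\medskip
\noindent\textbf{Step 3: Predicting the next sample.}
Write $I(\,\cdot\,;\,\cdot\,)$ for mutual information. Take first $l=N$ and $J_\theta=\varnothing$. The identity $\sum_\theta\Ent(Gp_\theta)=\Ent(G)+I(x_W;\theta)$, together with \eqref{eq:lsi}, \eqref{eq:pieces} and \eqref{eq:u}, gives
$$
I(x_W;\xi_1,\ldots,\xi_N)\leq2\left(2A+\frac A{20}\right)\leq5A.
$$
By the chain rule, there is $l<N$ such that $\theta=(\xi_1,\ldots,\xi_l)$ satisfies
\begin{equation}\label{eq:pinning}
I(x_W;\xi_{l+1}\mid\theta)\leq\frac{5A}N.
\end{equation}
This is our variable $\theta$. Put
$$
a_j=u_j^2,\qquad
\bar a_j=\E[a_j\mid\theta],\qquad
J_\theta=\{j\in W:\bar a_j\geq\gamma\}.
$$
Then $\E|J_\theta|\leq A/\gamma$ by \eqref{eq:u}, which is (ii).

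Let $h(a,\bar a)=a\log(a/\bar a)-a+\bar a$. This function is nonnegative and homogeneous of degree one, and the relative entropy of two distributions is the sum of $h$ over the outcomes. Dropping the outcome $\xi_{l+1}=0$ from \eqref{eq:pinning}, we obtain
$$
\E\sum_{j\in W}h(a_j,\bar a_j)\leq2n\cdot\frac{5A}N=\frac{5A}\eta.
$$
Let $j\in W\setminus J_\theta$, so that $\bar a_j<\gamma$. If $a_j\geq\gamma\e^{\ell+1}$, then $h(a_j,\bar a_j)\geq\ell a_j$. Otherwise $a_j\leq\sqrt{\gamma\e^{\ell+1}}\,|u_j|\leq2n^{1/20}\sqrt\gamma\,|u_j|$. Hence, by \eqref{eq:u} and \eqref{eq:parameters},
\begin{equation}\label{eq:uncaught}
\E\sum_{j\in W\setminus J_\theta}u_j^2\leq\frac{5A}{\eta\ell}+2sn^{1/20}\sqrt\gamma\leq\frac A{40}+2sn^{1/20}\sqrt\gamma.
\end{equation}

\medskip
\noindent\textbf{Step 4: The remaining coordinates.}
The function $\Pr[\theta]F_\theta$ is the marginal of $Gp_\theta$ on $W\setminus J_\theta$. By \eqref{eq:marginal}, \eqref{eq:pieces} and \eqref{eq:uncaught},
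$$
\E\,\Dir\bigl(\sqrt{F_\theta}\bigr)
\leq\sum_\theta\sum_{i\in W\setminus J_\theta}\Dir_i\bigl(\sqrt{Gp_\theta}\bigr)
\leq\frac A{10}+4sn^{1/20}\sqrt\gamma.
$$
This is (iii).
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

\paragraph{The value that is forced.}
The value $b$ in Theorem~\ref{thm:main} cannot be prescribed. Take the family $E$ of Remark~\ref{rem:tribes} with $L$ of constant order. To obtain a trace of density close to $1$, one must meet a constant proportion of its $\Theta(n/\log n)$ blocks. So Theorem~\ref{thm:kkl} is sharp for a single family, and the second logarithm appears only when a family and its complement are considered together.

\paragraph{Other parameters.}
We have not optimized the constants, and the factor $r^5\eps^{-3}$ in \eqref{eq:main} is unlikely to be the correct one. It would be interesting to find the true dependence on $\eps$. It is also natural to ask how Theorem~\ref{thm:main} affects the lower bounds of Russell, Saks and Zuckerman~\cite{RSZ} for protocols with several rounds, which build on Theorem~\ref{thm:kkl}.

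\end{document}
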